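\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Lam}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\be}{\mathbf e}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Global controllability of viscous compressible fluids]{Hodge--Carleman estimates and small-time global exact controllability of the compressible Navier--Stokes equations in three dimensions}
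\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the barotropic compressible Navier--Stokes equations in a bounded domain of $\R^3$, with controls on the boundary. We prove that every $H^2$ state with positive density, of arbitrary size, can be steered exactly to any constant state, including rest, in any positive time, along a strong solution with positive density. Thin channels of vacuum are driven through the fluid and inflated into a fine array of holes. Forces in the holes accelerate the fluid to a prescribed speed, and a Runge argument moves these forces out of the domain. The original fluid then leaves, and its replacement is brought exactly to a constant state by a Carleman estimate for the Hodge potentials of the velocity.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain and let $T>0$. The density $\rho$ and the velocity $u$ of a viscous barotropic gas satisfy
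\begin{equation}\label{eq:main}
\partial_t\rho+\dv(\rho u)=0,\qquad \rho(\partial_tu+u\cdot\nabla u)-\Lam u+\nabla p=0\qquad\text{in }(0,T)\times\Omega,
\end{equation}
where
\[
\Lam=\mu\Delta+(\lambda+\mu)\nabla\dv,\qquad p=A\rho^\gamma,\qquad \mu>0,\quad\lambda+\mu\ge0,\quad A>0,\quad\gamma\ge1 .
\]
No boundary condition is imposed: the controls are the trace of $u$ on $\partial\Omega$ and the trace of $\rho$ where the gas enters. We ask whether an arbitrary initial state can be brought exactly to rest at time $T$.

For incompressible fluids, small-time global exact controllability was obtained by Fursikov and Imanuvilov \cite{FI99} with controls on the whole boundary, and by Coron, Marbach and Sueur \cite{CMS20} with Navier conditions on an uncontrolled part. Both works use the return method of Coron \cite{Cor07}. For \eqref{eq:main}, Ervedoza, Glass, Guerrero and Puel \cite{EGGP12} proved local exact controllability in one dimension near constant states with nonzero velocity, and Ervedoza and Savel \cite{ES18} treated nonconstant one-dimensional targets. The closest result to ours is due to Ervedoza, Glass and Guerrero \cite{EGG16}. In dimensions two and three, with controls on the whole boundary, they steer small perturbations of a constant state with nonzero velocity back to that state, in a time long enough for the flow to cross the domain. Local results for heat-conducting and for magnetic fluids are in \cite{Mol19,Tao26}. At rest the linearized system is not null controllable \cite{CRR12}. Koike, Sueur and Vergara-Hermosilla \cite[Sections~1.2 and~1.3]{KSV24} observe that this leaves the nonlinear problem at rest undecided, and they single out global controllability as a problem for future research. We know of no published global exact controllability theorem for \eqref{eq:main} in more than one dimension.

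There are two difficulties. The density is transported, so the particles have to be moved out of $\Omega$ at a speed of order $1/T$, and there is no incompressible pressure to carry the action of the boundary to the interior. For the viscous Burgers equation, which also lacks such a pressure, small-time global controllability is false \cite{GI07}. Moreover, one cannot wait for the solution to decay, since smooth solutions may implode \cite{MRRS22}.

Our starting point is the work of Seminario-Huertas \cite{SH26} on damped elastic waves. There the Lam\'e system is split by the Hodge decomposition into two families of equations with different speeds, and one convex weight without critical points gives a Carleman estimate for both. It is also shown there that the damping may act on a set of arbitrarily small volume, if this set cuts the body into small cells. We use the first idea to reach the target exactly. The second suggests acting on a fine set of small volume inside the gas. In our problem no such set is given, and the boundary control has to create it. This is possible because \eqref{eq:main} reduces to $\Lam u=0$ where $\rho=0$. Hence a region of vacuum which is connected to the exterior, however thin, transmits arbitrary forces approximately.

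We obtain the following results.
\begin{enumerate}[label=(\alph*)]
\item Forces supported in vacuum give any prescribed velocity to an arbitrary initial state, in an arbitrarily short time and with uniform bounds (Proposition~\ref{prop:accel}). They can be replaced by forces outside $\Omega$ (Proposition~\ref{prop:runge}).
\item A constant state with speed $M$ can be reached exactly, in time $16/M$, from a neighbourhood of radius $e^{-CM}$ (Theorem~\ref{thm:local}).
\item Every $H^2$ state with positive density can be steered to every constant state in every time $T>0$, along a strong solution with positive density (Theorem~\ref{thm:main}). This is the main result. It removes the smallness of the data, the lower bound on $T$ and the condition of nonzero velocity from the three-dimensional theorem of \cite{EGG16}.
\end{enumerate}

Several tools are borrowed. The estimate of the material derivative is Hoff's \cite{Hof95}, and Section~\ref{sec:wp} follows the theory of solutions with vacuum in \cite{CCK04,HLX11}. The channels are variants of the Rankine half-body, and spreading a force over small holes is familiar from homogenization. Runge approximation goes back to Lax and Malgrange \cite{Mal56}; for its use in viscous flow control see \cite{GH16}. The reduction to a weakly coupled parabolic--transport pair, and the time profile of the weight, are adapted from \cite{EGG16,BEG16}. Shear flows were used as reference trajectories in \cite{GIP12}.

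The result has some limitations. The controls act on the whole boundary, the targets are constant, and the cost is not estimated. Along the trajectory the density is positive but very small in some regions. For $H^2$ data the solution is obtained in $H^s$ with $s<2$.

Sections~\ref{sec:hodge} and~\ref{sec:wp} contain the basic estimates and the well-posedness theory. Statement (a) is proved in Sections~\ref{sec:accel} and~\ref{sec:runge}, statement (b) in Section~\ref{sec:HC}, and the main theorem in Section~\ref{sec:global}.

\section{The Lam\'e operator and the material derivative}\label{sec:hodge}

\subsection{Notation}
We fix the target density $\rho_*>0$ and a unit vector $\be$, and we set $\nu=\lambda+2\mu$ and $P=p-A\rho_*^\gamma$. The ball of centre $x$ and radius $R$ is $B_R(x)$, and $B_R=B_R(0)$. The norm of $L^m(\R^3)$ is $\|\cdot\|_m$, and $L^2H^s$ stands for $L^2(0,t;H^s(\R^3))$. Given a velocity $u$, we write
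\[
\dot f=Df=\partial_tf+u\cdot\nabla f,\qquad \cD f=Df+f\dv u .
\]
A pair $(\rho,u)$ is called \emph{regular} if $\rho\ge0$, $\cD\rho=0$, and
\[
\rho-\rho_*,\ P\in L^\infty H^2,\qquad u\in L^\infty H^2\cap L^2H^3\cap H^1H^1,\qquad \sqrt\rho\,\dot u\in L^\infty L^2 .
\]
Its flow $X(t,\cdot)$ is then a $C^1$ diffeomorphism with $X-\mathrm{id}\in H^3$. If $J$ is its Jacobian, then $\rho(t,X)J=\rho(0)$. By the Chebyshev and Sobolev inequalities, applied on $\{\rho<\rho_*/2\}$,
\begin{equation}\label{eq:poincare}
\|w\|_2\le C\bigl(\|\sqrt\rho\,w\|_2+\|\rho-\rho_*\|_2^{2/3}\|\nabla w\|_2\bigr),\qquad w\in H^1 .
\end{equation}

\subsection{The Hodge structure}
Let $\Lam^{-1}$ be the convolution with the Kelvin matrix, which is homogeneous of degree $-1$. Since $\Lam=\nu\nabla\dv-\mu\curl\curl$,
\begin{equation}\label{eq:hodge}
\nu\dv\Lam^{-1}=\Delta^{-1}\dv,\qquad \nu\Lam^{-1}\nabla=\nabla\Delta^{-1}.
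\end{equation}

\begin{lemma}\label{lem:ell}
Let $\nabla w\in L^2$ and $\Lam w=f+\nabla h$, and set $m=\|f\|_2+\|f\|_6+\|h\|_2+\|h\|_\infty$. Then
\begin{gather*}
\|\nabla w\|_6\le C(\|f\|_2+\|h\|_6),\qquad \|\nabla w\|_{10}+\|\dv w\|_\infty\le Cm,\\
|w(x)-w(y)|\le Cm|x-y|\log\frac1{|x-y|}\quad\text{for }|x-y|\le\tfrac13,\\
\|\nabla w\|_\infty\le Cm+C(1+\|h\|_\infty)\log(3+\|\nabla h\|_6).
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{eq:hodge}, $w=w_1+w_2$ with $\nabla w_2=\nu^{-1}\nabla^2\Delta^{-1}h$ and $\Lam w_1=f$. The Calder\'on--Zygmund theorem bounds $\nabla^2w_1$ in $L^2$ and in $L^6$, hence $\nabla w_1$ in $L^6\cap L^\infty$. For $w_2$ we use $\dv w_2=h/\nu$, the same theorem, and the classical logarithmic bounds for the Newtonian potential.
\end{proof}

\begin{lemma}\label{lem:hoff}
Let $(\rho,u)$ be regular, let $b$ be smooth with compact support, and let $v=u-b$ satisfy $\rho\dot v-\Lam v+\nabla p=f$ with $\partial_tf\in L^2H^{-1}$. Then
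\[
\frac{d}{dt}\|\sqrt\rho\,\dot v\|_2^2+\mu\|\nabla\dot v\|_2^2\le C\bigl\||\nabla u||\nabla v|\bigr\|_2^2+C\|p\nabla u\|_2^2+2\langle\cD f,\dot v\rangle .
\]
\end{lemma}

\begin{proof}
For every function $h$,
\begin{equation}\label{eq:comm}
\cD\partial_ih=\partial_i\cD h-\partial_j(h\,\partial_iu_j).
\end{equation}
We have $\cD\nabla v=\nabla\dot v+O(|\nabla u||\nabla v|)$ and $\cD p=(1-\gamma)p\dv u$. Applying $\cD$ to the equation therefore gives
\[
\cD(\rho\dot v)-\Lam\dot v=\cD f+\dv O\bigl(|\nabla u||\nabla v|+p|\nabla u|\bigr).
\]
We test with $\dot v\in L^2H^1$ and use $2\langle\cD(\rho\dot v),\dot v\rangle=\frac d{dt}\|\sqrt\rho\,\dot v\|_2^2$. This identity follows by mollifying in time and applying Friedrichs' lemma, because $\partial_t(\rho\dot v)\in L^2H^{-1}$ and $\partial_t\rho\in L^\infty H^1$.
\end{proof}

\section{Assumptions and well-posedness}\label{sec:wp}

We work on $\R^3$, for $0\le t\le1$, with two additional transported scalars $c$ and $q$:
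\begin{equation}\label{eq:ext}
\cD\rho=\cD c=Dq=0,\qquad \rho(\dot u-g)-\Lam u+\nabla p=F-Q(t)\nabla q+c\,a(t).
\end{equation}
A \emph{strong solution} is a solution with $(\rho,u)$ regular and $c,q\in L^\infty H^2$. Let $\cF=L^2H^1\cap H^1H^{-1}$, which embeds in $C([0,1];L^2)$.

\begin{assumption}\label{ass}
The scalar $Q(t)$ and the vectors $a(t)$ and $g(t,x)$ are smooth, $g$ has compact support, $F\in\cF$, and all four vanish at $t=0$. The initial density is $\rho_0=\sigma^6$ with $\sigma\ge0$. The functions $\sigma-\rho_*^{1/6}$, $u_0$, $c_0$ and $q_0$ belong to $H^2$ and have compact support, and $\supp u_0\subset\{\sigma>0\}$.
\end{assumption}

We fix $0\le\zeta\in C_c^\infty(\R^3)$, positive on $\{\sigma=0\}$, and we set
\[
\cN(t)=\|\rho\|_\infty+\|c\|_\infty+\|\rho-\rho_*\|_2+\|u\|_{H^1}+\|\nabla u\|_4 .
\]

\begin{proposition}\label{prop:wp}
Let Assumption~\ref{ass} hold.
\begin{enumerate}[label=(\roman*)]
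\item There is a unique local strong solution of \eqref{eq:ext}. It can be continued as long as $\cN$ stays bounded.
\item Suppose that it exists on $[0,t_1]$. Replace $\sigma$ by $\sigma+\varepsilon_j\zeta$ and $F$ by $F_j$, where $0\le\varepsilon_j\to0$, $F_j\to F$ in $\cF$ and $F_j(0)=0$. For large $j$ the new solution exists on $[0,t_1]$, and $(\rho_j-\rho,u_j-u)\to0$ in $C([0,t_1];H^s)$ for all $s<2$. If $\varepsilon_j>0$, then $\inf\rho_j>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta$ range over $\rho-\rho_*$, $P$, $c$ and $q$, and put
\[
Z=1+\|\sqrt\rho\,\dot u\|_2^2+\|u\|_{H^1}^2+\sum_\theta\|\theta\|_{H^2}^2 .
\]
With $f=F+\rho g-Q\nabla q+ca$, formula \eqref{eq:comm} gives
\begin{equation}\label{eq:Df}
\cD f=\partial_tF+\dv(F\otimes u)+\rho\dot g-Q'\nabla q+\dv O(|Qq||\nabla u|)+ca' .
\end{equation}

\emph{Step 1 (conditional bounds).} Suppose that $\cN\le R$, and that $Z$ is bounded near $t=0$. Then $u$ is bounded, so $c$ and $q$ are supported in a fixed ball, and $\cD f$ is bounded in $L^2H^{-1}$. Lemma~\ref{lem:hoff} with $b=0$ and \eqref{eq:poincare} bound $\sqrt\rho\,\dot u$ in $L^\infty L^2$ and $\dot u$ in $L^2H^1$.

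Let $z=3+\sum_\theta\|\nabla\theta\|_6$ and $m=1+\|\dot u\|_{H^1}+\|F\|_{H^1}$, so that $m$ is bounded in $L^2(0,t)$. The momentum equation and Lemma~\ref{lem:ell} give $\|\nabla^2u\|_6\le C(m+z)$ and $\|\nabla u\|_\infty\le C(m+\log z)$. The transport equations give
\[
z'\le C\|\nabla u\|_\infty z+C\|\nabla^2u\|_6\le Cmz\log z .
\]
Thus $z$ and $\int\|\nabla u\|_\infty\,dt$ are bounded. The same computation in $L^2$ is linear, and it bounds $\theta$ in $L^\infty H^1$ and $u$ in $L^\infty H^2$. Finally,
\[
\|u\|_{H^3}\le C\Bigl(m+\sum_\theta\|\theta\|_{H^2}\Bigr),\qquad \frac d{dt}\|\theta\|_{H^2}\le C\|\nabla u\|_\infty\|\theta\|_{H^2}+C\|u\|_{H^3}.
\]
Hence $Z$ and all the norms of a strong solution are bounded in terms of $R$ and the data. No lower bound on $\rho$ has been used.

\emph{Step 2 (short times).} Without a bound on $\cN$, the momentum equation gives $\|u\|_{H^2}\le\Pi(Z)$ and $\|u\|_{H^3}\le\Pi(Z)(1+\|\nabla\dot u\|_2+\|F\|_{H^1})$, for some increasing function $\Pi$. Enlarging $\Pi$, we deduce from Lemma~\ref{lem:hoff} and the transport equations that
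\[
Z'+\tfrac\mu2\|\nabla\dot u\|_2^2\le\Pi(Z)\bigl(1+\|F\|_{H^1}^2+\|\partial_tF\|_{H^{-1}}^2\bigr).
\]
So a bound for $Z$ at one time persists for a further time depending only on that bound, uniformly for $F$ in a compact subset of $\cF$.

\emph{Step 3 (differences).} Consider two strong solutions, the second marked with a tilde. Let $w=\tilde u-u$, and let $\delta$ denote the other differences. Then
\[
\tilde\rho\,\tilde Dw-\Lam w=-\delta\rho\,(\dot u-g)-\tilde\rho\,w\cdot\nabla u-\nabla(\delta P+Q\,\delta q)+\delta c\,a+\delta F .
\]
Also $\frac d{dt}\|\delta\theta\|_2\le C\|\nabla\tilde u\|_\infty\|\delta\theta\|_2+C\|\nabla w\|_2$, since $\|w\cdot\nabla\theta\|_2\le\|w\|_6\|\nabla\theta\|_3$. We test with $w$, using \eqref{eq:poincare} and $\|\delta\rho\,\dot u\cdot w\|_1\le\|\delta\rho\|_2\|\dot u\|_3\|w\|_6$. The Gronwall lemma gives
\[
\sup_t\sum_\theta\|\delta\theta\|_2+\|w\|_{L^2H^1}\le C\Bigl(\sum_\theta\|\delta\theta(0)\|_2+\|\delta F\|_{L^2L^2}\Bigr).
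\]
This proves uniqueness. By interpolation, if the strong norms stay bounded and the right-hand side tends to zero, then the differences tend to zero in $C([0,t];H^s)$ for all $s<2$. In particular $\cN$ converges uniformly.

\emph{Step 4 (conclusion).} For the data $\sigma+\varepsilon\zeta$ with $\varepsilon>0$ the density is bounded below. The classical iteration between the transport equations and the linear parabolic system \cite{Val83,CCK04} then gives a local strong solution; $c$ and $q$ are treated like $\rho$. This solution persists while its strong norms are bounded, because they control $\inf\rho$. The quantity $Z(0)$ is bounded independently of $\varepsilon$, since $\supp u_0\subset\{\sigma>0\}$ and $\rho^{-1/2}\nabla p$ is a constant multiple of $\sigma^{6\gamma-4}\nabla\sigma$. Steps 2 and 3 give a limit as $\varepsilon\to0$ on a short interval.

Suppose that the approximations converge, with bounded strong norms, on each $[0,t]$ with $t<t_*$, and that the limit satisfies $\cN\le R$ there. For small $\varepsilon$ they satisfy $\cN\le R+1$ on $[0,t]$. By Step 1 their bounds are then independent of $t$, and by Step 2 they extend beyond $t_*$. This proves (i).

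For (ii), let $R=\sup_{[0,t_1]}\cN$. As long as $\cN_j\le R+1$, Steps 1 and 3 show that $\cN_j\le R+\frac12$ for large $j$. Hence (i) and Step 3 apply on all of $[0,t_1]$.
\end{proof}

\section{Vacuum channels and acceleration of the gas}\label{sec:accel}

From now on the data satisfy Assumption~\ref{ass} and
\begin{equation}\label{eq:data}
\{\rho_0=0\}=\{2\le|x|\le30\},\qquad \rho_0=\rho_*\ \text{ for }|x|\ge31,\qquad \supp u_0\subset B_2 .
\end{equation}
For a strong solution we set
\[
\cV(t)=X(t,\{2<|y|<30\}),\qquad \cV=\{(t,x):x\in\cV(t)\}.
\]
The set $\cV(t)$ is open and connected, and $\rho=0$ there. We fix $\chi_1\in C_c^\infty(B_3)$ with $0\le\chi_1\le1$ and $\chi_1=1$ on $B_{5/2}$. In a frame with acceleration $a(t)$ the gas feels the inertial force $-\rho a$. We shall balance it by forces in the vacuum.

\begin{proposition}\label{prop:accel}
There are $t_0,\delta_0>0$, depending only on the data, with the following property. Let $\delta<\delta_0$ and $a\in C_c^\infty((2\delta,3\delta);\R^3)$. Then there is $F\in\cF$, supported in $\{0<t<3\delta\}$, such that the solution of \eqref{eq:ext} with $c=q=0$ and $g=-\chi_1a$ exists on $[0,t_0]$ and satisfies
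\begin{equation}\label{eq:accel}
\supp F\cap\{|x|\le2\}\subset\cV,\qquad \rho=0\ \text{ for }10\le|x|\le29 .
\end{equation}
\end{proposition}

\begin{proof}
We first solve \eqref{eq:ext} with $g=0$ and $F=-\Lam b$. Here $b$ is smooth and supported in $(0,\delta)\times B_9$, and $Q$ is supported in $[\delta,2\delta]$. The scalars $c$ and $q$ will be prescribed at time $\delta$. This is allowed: they have no effect before that time, and their pull-backs to $t=0$ belong to $H^2$. The field $v=u-b$ satisfies
\[
\rho\dot v-\Lam v+\nabla p=f,\qquad f=-\rho\dot b-Q\nabla q+ca .
\]
Two small parameters $d$ and $r_0$ are chosen after $\delta$ and $a$, in this order. On $[0,\delta]$, $o(1)$ refers to $r_0\to0$ with $d$ fixed. After time $\delta$ it refers to $d\to0$, uniformly in the later choices. Constants $C$ depend only on the data. Constants $C'$ may depend on $\delta$ and $a$ and, in Steps 2 and 3 only, on $d$.

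\emph{Step 1 (the continuity argument).} Let
\[
Y=\|\sqrt\rho\,\dot v\|_2^2+\|v\|_{H^1}^2+\|\rho-\rho_*\|_2^2 .
\]
Near $t=0$ the solution is the uncontrolled one, for which $Y\le Y_0$ on some initial interval. We work on the largest interval contained in $[0,t_0]$ on which
\begin{equation}\label{eq:boot}
Y(t)+\frac\mu4\int_0^t\|\nabla\dot v\|_2^2\le Y_0+1,\qquad J\ge\frac12 ,
\end{equation}
and on which \eqref{eq:geom} below holds if $\delta\le t\le3\delta$. In particular $\rho\le C$.

Write $v=v^\flat+v^\sharp$ with $v^\sharp=-\Lam^{-1}f$, so that $\Lam v^\flat=\rho\dot v+\nabla P$. Lemma~\ref{lem:ell} gives $\|\nabla v^\flat\|_6\le C$. It also shows that
\[
\ell(t)=C(1+\|\nabla\dot v\|_2)
\]
bounds $\|\nabla v^\flat\|_{10}$, $\|\dv v^\flat\|_\infty$ and the log-Lipschitz constant of $v^\flat$. By \eqref{eq:boot}, $\int_0^t\ell\le C\sqrt t$. We shall prove that
\begin{gather}
\|\nabla v^\sharp\|_2+\|\nabla v^\sharp\|_6+\|\nabla b\|_2=o(1),\qquad
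\bigl\||\nabla b||\nabla v|\bigr\|_2+\|\cD f\|_{\dot H^{-1}}\le o(1)\,\ell,\label{eq:small}\\
\int_0^t\dv(b+v^\sharp)\,dt'\ge-\frac15\quad\text{along every trajectory.}\label{eq:div}
\end{gather}

The first part of \eqref{eq:small} gives $\|\nabla v\|_4+\|v\|_\infty+\|v^\flat\|_\infty\le C$ and $\|v^\sharp\|_\infty=o(1)$. We choose $t_0$ so that $\int\ell\le10^{-3}$ and $t_0(\|v\|_\infty+\|v^\flat\|_\infty+1)\le\frac14$. Next,
\[
\frac d{dt}\|v\|_{H^1}^2\le C\|\dot v\|_{H^1}+C\bigl\||\nabla u||\nabla v|\bigr\|_2+C\|\nabla u\|_2,\qquad \frac d{dt}\|\rho-\rho_*\|_2^2\le C\|\nabla u\|_2 .
\]
Together with Lemma~\ref{lem:hoff}, \eqref{eq:poincare} and \eqref{eq:small}, these give $Y'+\frac\mu4\|\nabla\dot v\|_2^2\le C$. By \eqref{eq:div}, $\log J\ge-\frac15-10^{-3}$. Thus, after decreasing $t_0$ so that $Ct_0\le\frac12$, both inequalities in \eqref{eq:boot} are strict. Since $\cN$ is bounded under \eqref{eq:boot} and \eqref{eq:small}, Proposition~\ref{prop:wp} gives existence on $[0,t_0]$.

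For $t\ge3\delta$ we have $b=f=0$, so that \eqref{eq:small} and \eqref{eq:div} need only be checked before that time.

\emph{Step 2 (moving sources, $0\le t\le\delta$).} Let $0\le\psi\in C_c^\infty(B_1)$ be radial, with $\int\psi=12\pi$, and set
\[
S_0=\nu\Lam^{-1}\nabla\psi,\qquad S_1=\nu\Lam^{-1}(\psi\be).
\]
By \eqref{eq:hodge}, $S_0(y)$ is a nonnegative multiple of $y$, equal to $3y/|y|^3$ for $|y|\ge1$. Moreover
\[
\dv S_0=\psi,\qquad \dv S_1=S_0\cdot\be .
\]
Let $z_1,\dots,z_N$ be the points of a square lattice of mesh $d^2/100$ in $\be^\perp$ with $|z_j|\le5$. Put $U=10/\delta$ and $x_j(t)=z_j+(Ut-5)\be$, and define
\[
b=U\vartheta_0(t)\chi_0(x)\sum_j(S_0+\eta S_1)\Bigl(\frac{x-x_j(t)}{r_0}\Bigr).
\]
The cut-offs take values in $[0,1]$. The function $\chi_0\in C_c^\infty(B_9)$ equals $1$ on $B_8$, and $\vartheta_0\in C_c^\infty((0,\delta))$ equals $1$ on $I=[\delta/10,9\delta/10]$. The number $\eta>0$ is such that $\eta N$ is a small constant. In $B_8$, the force $\Lam b$ is supported in the \emph{cores} $\overline{B_{r_0}(x_j(t))}$. The term $\eta S_1$ makes the gas expand in front of each source. It will dominate the compression by the ram pressure, which a particle could otherwise feel during the whole passage.

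The space-time derivatives of order $k\le2$ satisfy
\begin{equation}\label{eq:b}
|\partial^kb|\le C'\sum_jr_0\,(r_0+|x-x_j|)^{-1-k}\,\mathbf 1_{B_9}.
\end{equation}
So $b$ is bounded, $\|\partial b\|_m=o(1)$ for $m<3$, and $\|\partial^2b\|_m=o(1)$ for $m<3/2$. It follows that $\|\dot b\|_m\le o(1)(1+\|v\|_\infty)$ for $m<3$. Since
\[
\|v\|_\infty\le C(1+\|\nabla v^\sharp\|_6)\le C(1+\|\dot b\|_2),
\]
we get $\|v\|_\infty\le C$. Then $\|\nabla v^\sharp\|_m=o(1)$ for $2\le m\le10$, and
\[
\bigl\||\nabla b||\nabla v|\bigr\|_2\le\|\nabla b\|_{5/2}\|\nabla v\|_{10}\le o(1)\,\ell .
\]
Furthermore $\cD f=-\rho\ddot b$, where
\[
\ddot b=\partial_t^2b+2u\cdot\nabla\partial_tb+(u\otimes u):\nabla^2b+(\dot v+\dot b)\cdot\nabla b .
\]
Hence $\|\cD f\|_{6/5}\le o(1)(1+\|\dot v\|_6)$, and \eqref{eq:small} holds. We take $\delta_0<t_0/8$ so small that $\|v\|_\infty\le U/4$.

To prove \eqref{eq:div}, follow a trajectory $x(t)$ and set
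\[
\varsigma=x\cdot\be-(Ut-5),\qquad \omega=\frac{r_0}{r_0+|\varsigma|},\qquad \beta=U\vartheta_0\chi_0\sum_jS_0\Bigl(\frac{x-x_j}{r_0}\Bigr)\cdot\be .
\]
All the sources lie in the plane $\varsigma=0$. Hence $\beta\le0$ where $\varsigma\le0$, $\beta\ge0$ where $\varsigma\ge0$, and $|\beta|\le CUN\omega^2$. Moreover
\begin{equation}\label{eq:axial}
\varsigma'\le\beta-\frac U2,\qquad \dv b\ge\frac\eta{r_0}\beta-o(1),\qquad |\dv v^\sharp|\le C'\omega .
\end{equation}
The last bound comes from \eqref{eq:b} and
\[
\int|x-y|^{-2}(r_0+|y-x_j|)^{-2}\,dy\le C(r_0+|x-x_j|)^{-1}.
\]
Once $\varsigma\le0$, it decreases with speed at least $U/2$. Therefore
\[
\frac\eta{r_0}\int\beta_-\,dt\le C\eta N\le\frac1{10}.
\]
Multiplying the first inequality of \eqref{eq:axial} by $\omega\le1$ and integrating, we also find
\[
\frac U2\int\omega\,dt\le\int\beta_+\,dt+C'r_0\log\frac1{r_0}.
\]
Consequently, for small $r_0$,
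\[
\int\dv(b+v^\sharp)\,dt\ge\Bigl(\frac\eta{r_0}-C'\Bigr)\int\beta_+\,dt-\frac1{10}-o(1)\ge-\frac18 .
\]

\emph{Step 3 (the channels).} For $t\le\delta/10$ the sources lie in $\{x\cdot\be\le-4\}$, so that $b=o(1)$ in $B_3$. During this time the particles issued from $\overline{B_2}$ stay in $B_3$. Those issued from $\{|x|\ge30\}$ never enter $B_{29}$. Thus the cores lie in $\cV$ at time $\delta/10$. For $t\in I$ and $|y|=1$,
\[
\bigl(u(t,x_j+r_0y)-U\be\bigr)\cdot y\ge U\bigl(3-1-\tfrac14-C\eta N-o(1)\bigr)>0 .
\]
No particle enters a core during $I$, so the cores remain in $\cV$ for $t\in I$. For $t\notin I$ they do not meet $\overline{B_2}$.

We claim that
\begin{equation}\label{eq:dense}
\operatorname{dist}(x,\cV(\delta))\le d/10\qquad\text{for all }x\in B_{7/2}.
\end{equation}
The trajectory of $v^\flat$ which arrives at $x$ at time $\delta$ stays in $B_4$. It therefore crosses the plane of the sources at some time $t_1\in I$, within $d^2/100$ of some $x_j(t_1)$. Consider the trajectory of $u$ which starts from $x_j(t_1)$ at that time. It lies in $\cV$ and satisfies $\varsigma\le-U(t-t_1)/2$. Along it $\int(|b|+|v^\sharp|)\,dt=o(1)$, by \eqref{eq:b}. By Osgood's lemma, the distance between the two trajectories at time $\delta$ is at most $(d^2/100+o(1))^{0.99}\le d/10$. This is \eqref{eq:dense}, and $r_0$ is now fixed.

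\emph{Step 4 (inflation, $\delta\le t\le2\delta$).} Set
\[
r=d^{1.4},\qquad d_-=d^{1.01},\qquad d_+=d^{0.99}.
\]
Let $K_i$ be the cubes of a grid of mesh $d$ which meet $B_3$. There are at most $Cd^{-3}$ of them. By \eqref{eq:dense} we can choose closed balls $E_i\subset K_i\cap\cV(\delta)$, of a common radius $r_1\le r$, at mutual distance at least $d/2$. At time $\delta$ we prescribe $q$ and $c$ as follows.
\begin{itemize}
\item The function $q$ is smooth, $0\le q\le1$, $\supp q\subset\bigcup E_i$, and $q=1$ on the concentric balls $\frac12E_i$.
\item We take $c=\varrho-\chi_1\rho$ with $\varrho=\sum\varrho_i$. Here $\varrho_i\in C_c^\infty(\frac12E_i)$, $0\le\varrho_i\le Cd^3r_1^{-3}$, and $\int\varrho_i=\int_{K_i}\chi_1\rho$.
\end{itemize}
We extend $\varrho_i$ to later times by $\cD\varrho_i=0$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ for $t\le\delta$ and to $1$ for $t\ge2\delta$. Put
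\[
h=r_1+r\vartheta^2,\qquad Q=3\nu h'/h .
\]
Then $0\le Q\le C'(r/h)^{1/2}$ and $|Q'|\le C'r/h$.

Let $E_i(t)$ and $K_i(t)$ be the transported sets, and let $J_\delta$ be the Jacobian of the flow starting at time $\delta$. The remaining conditions in the continuity argument are
\begin{equation}\label{eq:geom}
\operatorname{dist}(E_i(t),E_j(t))\ge d_-\ \ (i\ne j),\qquad \operatorname{diam}K_i(t)\le d_+,\qquad \Bigl|\log J_\delta-3q\log\frac h{r_1}\Bigr|\le1 .
\end{equation}
They imply $|E_i(t)|\le Ch^3$, and hence
\[
\|Qq\|_m^m+\|Q'q\|_2^2\le C'r^3d^{-3}=o(1),\qquad 2\le m\le6 .
\]
Here $v^\sharp=\nu^{-1}\nabla\Delta^{-1}(Qq)$. In view of \eqref{eq:Df}, this gives \eqref{eq:small}. Since $\dv v^\sharp=Qq/\nu\ge0$, \eqref{eq:div} persists.

We also need a pointwise bound for $v^\sharp$. By rearrangement, $\int_{E_i(t)}|x-y|^{-2}dy\le Ch$. At most one of the sets $E_i(t)$ lies at distance less than $d_-/2$ from $x$. The points of the other sets which are nearest to $x$ form a $d_-$-separated subset of $B_4$, so the sum of their inverse squared distances to $x$ is at most $Cd_-^{-3}$. Therefore
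\begin{equation}\label{eq:vq}
\|v^\sharp\|_\infty\le CQ\,(h+h^3d_-^{-3})\le C'd^{1.17}.
\end{equation}

\emph{Step 5 (acceleration, $2\delta\le t\le3\delta$).} Now $Q=0$, and \eqref{eq:geom} gives $\varrho_i\le Cd^3r^{-3}$. We have $c=\sum c_i$, where $c_i$ is supported in $K_i(t)$, $\int c_i=0$ and $\|c_i\|_1\le Cd^3$. Also $|c-\varrho|\le C$.

Let $k$ be a kernel which is homogeneous of degree $-2$ and smooth away from $0$. We estimate $(k*c)(x)$.
\begin{itemize}
\item By the cancellation $\int c_i=0$, the cells at distance at least $2d_+$ from $x$ contribute at most $Cd^3d_+d_-^{-3}\log(1/d)$.
\item The other cells lie in $B_{3d_+}(x)$. Their part of $c-\varrho$ contributes at most $Cd_+$.
\item Among these cells, the nearest $\varrho_i$ contributes at most $Cd^3r^{-2}=Cd^{0.2}$, and the remaining $\varrho_i$ contribute at most $Cd^3d_+d_-^{-3}$.
\end{itemize}
For $|x|\ge5$ the cancellation gives $|k*c|\le Cd_+|x|^{-3}$. Hence
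\[
\|k*c\|_2+\|k*c\|_\infty\le Cd^{0.2}.
\]
We apply this to the kernels of $\nabla\Lam^{-1}$ and $\nabla\Delta^{-1}$. Since $f=ca$ and $\cD f=ca'$, we obtain \eqref{eq:small} and $\|\nabla v^\sharp\|_\infty=o(1)$. In particular \eqref{eq:div} holds.

\emph{Step 6 (conclusion).} Let $\Delta(t)$ be the distance between two particles, for $\delta\le t\le3\delta$. When $d^{1.1}\le\Delta\le\frac13$, \eqref{eq:vq} and Step 5 give
\[
|\Delta'|\le(\ell+o(1))\,\Delta\log(1/\Delta).
\]
In this range $\log(1/\Delta)$ changes by a factor between $0.998$ and $1.002$. So the first two inequalities in \eqref{eq:geom} are strict for small $d$. The third is strict because $\dv u=\dv v^\flat+Qq/\nu+o(1)$. This closes the continuity argument.

The pair $(\rho,u)$ also solves \eqref{eq:ext} without the additional scalars, with $g=-\chi_1a$ and
\[
F=-\Lam b-Q\nabla q+(c+\chi_1\rho)a\in\cF .
\]
After time $\delta$ the particles move by at most $\frac14$, so that $c+\chi_1\rho=\varrho$ near $\overline{B_2}$. The supports of $q$ and $\varrho$ lie in $\cV$. With Step 3, this proves the first assertion in \eqref{eq:accel}. The second holds because $u=v$ outside $B_9$.
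\end{proof}

\section{Removal of the interior forces}\label{sec:runge}

\begin{proposition}\label{prop:runge}
Let $t_0$, $\delta$ and $a$ be as in Proposition~\ref{prop:accel}. There is $F\in\cF$, vanishing near $t=0$, for $t\ge4\delta$ and for $|x|\le2$, such that the solution of \eqref{eq:ext} with $c=q=0$ and $g=-\chi_1a$ exists on $[0,t_0]$. It satisfies $\rho=0$ for $11\le|x|\le28$.
\end{proposition}

\begin{proof}
Let $(\rho,u)$ and $F$ be given by Proposition~\ref{prop:accel}. For small $\varepsilon>0$, the open set
\[
\cV'=\{(t,X(t,y)):\ 0<t<4\delta,\ 2+\varepsilon<|y|<30-\varepsilon\}
\]
contains the compact set $\supp F\cap\{|x|\le2\}$. Its time slices are connected and meet $\{|x|>2\}$. By a cut-off we write $F=F_1+F_2$, where $F_1$ has compact support in $\cV'$ and $F_2=0$ for $|x|\le2$.

\emph{Step 1 (Runge approximation).} We claim that $F_1$ belongs to the closure in $\cF$ of
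\[
\bigl\{\Lam z+G:\ z\in C_c^\infty(\cV'),\ G\in C_c^\infty(\cV'\cap\{|x|>2\})\bigr\}.
\]
Let $\Lambda\in\cF'$ annihilate this space. As a distribution, $\Lambda$ satisfies $\Lam\Lambda=0$ in $\cV'$ and vanishes in $\cV'\cap\{|x|>2\}$. Each point of $\cV'$ has a neighbourhood $I'\times W\subset\cV'$, where $W$ is connected and meets $\{|x|>2\}$. Testing $\Lambda$ in time against a function of $C_c^\infty(I')$ gives a solution of the Lam\'e system in $W$. This solution is analytic and vanishes on an open set, so it is zero. Thus $\Lambda=0$ in $\cV'$, and $\Lambda(F_1)=0$ by mollification. The claim follows from the Hahn--Banach theorem.

\emph{Step 2 (correction).} Write $F_1=\Lam z_j+G_j+R_j$ with $R_j\to0$ in $\cF$. By Proposition~\ref{prop:wp}(ii), for large $j$ the solution $(\rho_j,u_j)$ with force $F-R_j$ exists on $[0,t_0]$. Its flow and the inverse of its flow converge uniformly to those of $u$. Hence, for large $j$, $\rho_j=0$ on $\cV'$ and for $11\le|x|\le28$. Note that $\cV'$ does not depend on $j$. Since $z_j$ is supported in vacuum, $(\rho_j,u_j+z_j)$ is again a strong solution. Its force is $F-R_j-\Lam z_j=F_2+G_j$, which has the required support.
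\end{proof}

\section{Hodge--Carleman estimates and local controllability}\label{sec:HC}

We fix $s\in(3/2,2)$. A \emph{controlled trajectory} in $B_1$ is a solution of \eqref{eq:main} in $B_1$ such that
\begin{equation}\label{eq:class}
\inf\rho>0,\qquad \rho\in C_tH^s(B_1),\qquad u\in L^2_tH^{s+1}(B_1)\cap H^1_tH^{s-1}(B_1).
\end{equation}
Then $u\in C_tH^s(B_1)$, and controlled trajectories can be concatenated.

\begin{theorem}\label{thm:local}
There is $C_1>0$ such that the following holds for all $M\ge16$. If
\[
\|(\rho^0-\rho_*,\,u^0-M\be)\|_{H^s(B_1)}\le e^{-C_1M},
\]
then a controlled trajectory joins $(\rho^0,u^0)$ to $(\rho_*,M\be)$ in time $\tau=16/M$.
\end{theorem}

All constants in this section are independent of $\tau\le1$. In the frame moving with velocity $M\be$, the domain becomes $B_1(-tM\be)$. We set
\[
O=\{(t,x):0<t<\tau,\ x\in B_2(-tM\be)\}\subset(0,\tau)\times B_{18}.
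\]
Let $c_S=\mu/\rho_*$, $c_P=\nu/\rho_*$, $\kappa=p'(\rho_*)$ and $k=\kappa/c_P$. In the unknowns $r=\log(\rho/\rho_*)$ and $w=u-M\be$, the linearized operator is
\[
\mathcal P(r,w)=\bigl(\partial_tr+\dv w,\ \partial_tw-\rho_*^{-1}\Lam w+\kappa\nabla r\bigr).
\]
We look for $w=\nabla\alpha+\curl\Psi$ and $r=\pi-\alpha/c_P$. Substitution shows that $\mathcal P(r,w)=(f_0,\nabla f_P+\curl f_S)$ whenever
\begin{equation}\label{eq:pot}
\begin{gathered}
(\partial_t-c_S\Delta)\Psi=f_S,\qquad (\partial_t-c_P\Delta)\alpha+\kappa\pi-k\alpha=f_P,\\
(\partial_t+k)\pi-\frac k{c_P}\alpha=f_0+\frac{f_P}{c_P}.
\end{gathered}
\end{equation}

\subsection{Carleman weights}
Let $\theta_1\ge1$ be smooth on $(0,1)$, nonincreasing on $(0,\frac34]$, nondecreasing on $[\frac14,1)$, and equal to $1/t$ near $0$ and to $1/(1-t)$ near $1$. The function $\theta(t)=\tau^{-1}\theta_1(t/\tau)$ satisfies $\theta\ge1$, $|\theta'|\le C\theta^2$ and $|\theta''|\le C\theta^3$. Fix $x_0\notin\overline{B_{20}}$, and fix $m$ with $|x-x_0|^2\le m/4$ on $B_{20}$. We set
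\[
\phi=\theta(t)\bigl(m-|x-x_0|^2\bigr),\qquad \|f\|_*=\|e^{K\phi}f\|_{L^2((0,\tau)\times B_{20})}.
\]
This one weight serves for the three equations in \eqref{eq:pot}.

\begin{lemma}\label{lem:carleman}
For all large $K$ there are linear operators $\mathcal H_S$, $\mathcal H_P$ and $\mathcal T$ such that
\[
(\partial_t-c_i\Delta)\mathcal H_if=f\ \text{ in }(0,\tau)\times B_{20}\quad(i=S,P),\qquad (\partial_t+k)\mathcal Tf=f\ \text{ in }O,
\]
and
\[
K^{3/2}\|\mathcal H_if\|_*+\|\mathcal Tf\|_*\le C\|f\|_* .
\]
Moreover, for $\beta\ge0$, $0\le j\le s$ and $R\le20$, the functions $e^{\beta\theta}\mathcal Tf$ and $\tau e^{\beta\theta}\partial_t\mathcal Tf$ are bounded in $L^2(0,\tau;H^j(B_R))$ by $C$ times the norm of $e^{\beta\theta}f$ in that space.
\end{lemma}

\begin{proof}
Let $c\in\{c_S,c_P\}$, $\Phi=-K\phi$ and $y\in C_c^\infty((0,\tau)\times B_{20})$. The operator $e^\Phi(\partial_t+c\Delta)e^{-\Phi}$ has symmetric part $\mathcal S=c\Delta+c|\nabla\Phi|^2-\Phi_t$ and antisymmetric part $\mathcal A=\partial_t-2c\nabla\Phi\cdot\nabla-c\Delta\Phi$. Since $\nabla^2\Phi=2K\theta\,\mathrm{Id}$,
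\[
\|(\mathcal S+\mathcal A)y\|^2\ge([\mathcal S,\mathcal A]y,y)=\iint8c^2K\theta|\nabla y|^2+\bigl(32c^2K^3\theta^3|x-x_0|^2+\Phi_{tt}-4c\nabla\Phi\cdot\nabla\Phi_t\bigr)y^2 .
\]
The last two terms in the bracket are $O(K^2\theta^3)$. For large $K$ we obtain
\[
K^{3/2}\|e^{-K\phi}z\|_{L^2}\le C\|e^{-K\phi}(\partial_t+c\Delta)z\|_{L^2},\qquad z\in C_c^\infty((0,\tau)\times B_{20}).
\]
The Riesz representation theorem now provides $\mathcal H_S$ and $\mathcal H_P$.

In $O$ we have $x\cdot\be>-7$ when $t/\tau\le\frac5{16}$, and $x\cdot\be<-9$ when $t/\tau\ge\frac{11}{16}$. Let $h_1$ and $h_2$ be smooth steps from $0$ to $1$, which increase in $[\frac14,\frac5{16}]$ and in $[\frac{11}{16},\frac34]$ respectively. Let $\chi$ be a smooth function of $x\cdot\be$ with values in $[0,1]$, equal to $1$ for $x\cdot\be\le-9$ and to $0$ for $x\cdot\be\ge-7$. Then $h=\chi h_1(t/\tau)+(1-\chi)h_2(t/\tau)$ satisfies $\partial_th=0$ in $O$. We define
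\[
\mathcal Tf=(1-h)\int_0^te^{-k(t-t')}f(t')\,dt'-h\int_t^\tau e^{-k(t-t')}f(t')\,dt' .
\]
Then $(\partial_t+k)\mathcal Tf=f-\partial_th\int_0^\tau e^{-k(t-t')}f\,dt'$. The first term of $\mathcal Tf$ is present only for $t\le3\tau/4$, and the second only for $t\ge\tau/4$. In both of them $\theta(t)\le\theta(t')$, and all the bounds follow.
\end{proof}

\subsection{The linear and the nonlinear problem}
We fix $K$ so large that Step 2 below applies, and we set $\varpi(t)=\exp\bigl(\frac{Km}{2(\tau-t)}\bigr)$. Let $\cY$ be the Hilbert space of pairs $(r,w)$ on $(0,\tau)\times\R^3$ such that
\[
\varpi r,\ \varpi\,\partial_tr\in L^2H^s,\qquad \varpi w\in L^2H^{s+1},\qquad \varpi\,\partial_tw\in L^2H^{s-1}.
\]
Its elements vanish at $t=\tau$.

\begin{proposition}\label{prop:linear}
There is a linear operator $\mathcal K$, of norm at most $e^{C/\tau}$, with the following property. To data $(r^0,w^0)\in H^s$ and sources $(f_0,f_1)\in\varpi^{-2}(L^2H^s\times L^2H^{s-1})$ it assigns $(r,w)\in\cY$ such that $(r,w)(0)=(r^0,w^0)$ and $\mathcal P(r,w)=(f_0,f_1)$ in $O$.
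\end{proposition}

\begin{proof}
\emph{Step 1 (reduction).} By the $H^s$ energy estimate, the Cauchy problem on $\R^3$ has a solution which is bounded in the norm of $\cY$ without the weight. We multiply it by a function of $t/\tau$ which equals $1$ for $t\le\tau/4$ and $0$ for $t\ge\tau/2$, and we subtract the product. At a cost $e^{C/\tau}$, we may thus assume that the data vanish and that the sources vanish for $t\le\tau/4$.

Let $\chi\in C_c^\infty(\R^3)$ equal $1$ on $B_{20}$, and set
\[
f_P=\dv\Delta^{-1}(\chi f_1),\qquad f_S=-\curl\Delta^{-1}(\chi f_1).
\]
Then $f_1=\nabla f_P+\curl f_S$ in $B_{20}$. For $t\ge\tau/4$ we have $|\theta-(\tau-t)^{-1}|\le C/\tau$. Hence $e^{Km\theta}(f_0,f_P,f_S)$ is bounded in $L^2(0,\tau;H^s(B_{20}))$, again at a cost $e^{C/\tau}$.

\emph{Step 2 (a solution of \eqref{eq:pot}).} We put
\[
\Psi=\mathcal H_Sf_S,\qquad \alpha=\mathcal H_Py,\qquad \pi=\mathcal T\Bigl(f_0+\frac{f_P+k\alpha}{c_P}\Bigr).
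\]
It remains to solve $y+\kappa\pi-k\alpha=f_P$ for $y$. By Lemma~\ref{lem:carleman}, the operator acting on $y$ is the identity plus an operator of norm at most $CK^{-3/2}$ for $\|\cdot\|_*$. For large $K$ a Neumann series gives $y$. The first two equations of \eqref{eq:pot} then hold in $(0,\tau)\times B_{20}$, and the third holds in $O$.

\emph{Step 3 (regularity).} Suppose that, for all $\beta<3Km/4$ and $R<20$,
\[
e^{\beta\theta}(\alpha,\Psi)\in L^2(0,\tau;H^j(B_R)),\qquad e^{\beta\theta}\pi\in L^2(0,\tau;H^{\min(j,s)}(B_R)).
\]
This is true for $j=0$. Multiply $\alpha$ and $\Psi$ by $e^{\beta\theta}$ and by a spatial cut-off, and extend them by zero in time. Powers of $\theta$ are absorbed by slightly changing $\beta$, so no terms appear at $t=0$ or $t=\tau$. The resulting functions solve heat equations on $\R\times\R^3$ with sources in $L^2H^{\min(j-1,s)}$. By the Fourier transform they belong to $L^2H^{j'}\cap H^1H^{j'-2}$, where $j'=\min(j+1,s+2)$. Lemma~\ref{lem:carleman} then gives the corresponding bound for $\pi$ and $\partial_t\pi$.

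After four steps we reach $j=s+2$. We take $\beta=Km/2$, and we multiply $(r,w)=(\pi-\alpha/c_P,\nabla\alpha+\curl\Psi)$ by a cut-off supported in $B_{19}$ and equal to $1$ on $B_{18}$. Since $\varpi\le e^{C/\tau}e^{\beta\theta}$, the product belongs to $\cY$ with the required bound. It vanishes at $t=0$ because $\theta$ blows up there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\epsilon$ be the norm in the statement. Extend $\log(\rho^0/\rho_*)$ and $u^0-M\be$ to a pair $(r^0,w^0)$ of norm at most $C\epsilon$ in $H^s(\R^3)$. For small $(r,w)\in\cY$, let
\[
Z(t,y)=y-\int_t^\tau w(t',y)\,dt' .
\]
Since $\varpi$ is increasing,
\begin{equation}\label{eq:sup}
\varpi(t)\bigl(\|r(t)\|_{H^s}+\|Z(t)-\mathrm{id}\|_{H^{s+1}}\bigr)\le C\|(r,w)\|_{\cY}.
\end{equation}
Thus $Z(t)$ is a diffeomorphism. Composition with it, or with its inverse, is bounded on $H^j$ for $0\le j\le s+1$; see \cite{IKT13}.

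Let $\nabla^Z=(\nabla Z)^{-\top}\nabla$, and define $\dv^Z$ and $\Lam^Z$ accordingly. The pair $(\rho_*e^r,w)\circ Z^{-1}$ solves \eqref{eq:main} in the moving frame wherever $\mathcal P(r,w)=\mathcal R(r,w)$, with
\[
\mathcal R(r,w)=\Bigl((\dv-\dv^Z)w,\ \ \rho_*^{-1}(e^{-r}\Lam^Z-\Lam)w-\kappa\bigl(e^{(\gamma-1)r}\nabla^Z-\nabla\bigr)r\Bigr).
\]
As $s>3/2$, multiplication by $H^s$ is bounded on $H^s$ and on $H^{s-1}$. Hence
\[
\|\mathcal R\|_{H^s\times H^{s-1}}\le C\bigl(\|r\|_{H^s}+\|Z-\mathrm{id}\|_{H^{s+1}}\bigr)\bigl(\|r\|_{H^s}+\|w\|_{H^{s+1}}\bigr).
\]
By \eqref{eq:sup} and Proposition~\ref{prop:linear}, the map
\[
\Gamma(r,w)=\mathcal K\bigl((r^0,w^0)\circ Z(0),\ \mathcal R(r,w)\bigr)
\]
satisfies $\|\Gamma(r,w)\|_{\cY}\le e^{C/\tau}(\epsilon+\|(r,w)\|_{\cY}^2)$. If $\epsilon\le e^{-C_1M}$ with $C_1$ large, it preserves the ball of radius $2e^{C/\tau}\epsilon$.

On this ball $\Gamma$ is weakly sequentially continuous. Indeed, weak convergence in $\cY$ implies that $r$ and $\nabla Z$ converge in $C([0,\tau];H^{s'}_{\rm loc})$ for $3/2<s'<s$. This suffices to pass to the limit in $\mathcal R$ and in the initial data. The Schauder--Tychonoff theorem gives a fixed point. Since $|Z-\mathrm{id}|<1$, the image of $O$ contains the moving ball $B_1(-tM\be)$. Returning to the original frame, we obtain the controlled trajectory.
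\end{proof}

\section{Global controllability}\label{sec:global}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let $T>0$ and $s\in(3/2,2)$. Let $(\rho_0,u_0)\in H^2(\Omega)$ with $\inf\rho_0>0$, and let $(\rho_*,u_*)\in(0,\infty)\times\R^3$. Then \eqref{eq:main} has a solution with
\[
\inf\rho>0,\qquad \rho\in C([0,T];H^s(\Omega)),\qquad u\in L^2(0,T;H^{s+1}(\Omega))\cap H^1(0,T;H^{s-1}(\Omega)),
\]
such that $(\rho,u)(0)=(\rho_0,u_0)$ and $(\rho,u)(T)=(\rho_*,u_*)$.
\end{theorem}

The proof needs two more lemmas. The first one describes the gas which replaces the original one.

\begin{lemma}\label{lem:tail}
Let $\rho_0$ satisfy \eqref{eq:data}, and let $(\rho^o,u^o)$ be the strong solution with data $(\rho_0\mathbf 1_{\{|x|>2\}},0)$ and no forces. If $t_0$ is small, then $\rho^o=0$ in $[0,t_0]\times B_{29}$, and for every $\beta>0$
\[
\|(\rho^o-\rho_*,u^o)(t_0)\|_{H^s(B_1(x))}\le C_\beta e^{-\beta|x|},\qquad |x|\ge33 .
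\]
\end{lemma}

\begin{proof}
We omit the superscript. Choose $t_0$ so that the particles move by less than $1$. Then $\rho=0$ in $B_{29}$, and $\rho$ has a positive lower bound outside $B_{32}$. Let $W=\exp(\beta\min\{(|x|-32)_+,n\})$ and
\[
E=\int W^2\bigl(\rho|u|^2+|\rho-\rho_*|^2\bigr)\,dx .
\]
We test the equations with $W^2(\rho-\rho_*)$ and $W^2u$. The functions $\rho$ and $u$ are bounded, $|P|\le C|\rho-\rho_*|$, and $|\nabla W|\le C\beta\sqrt\rho\,W$. Therefore
\[
E'+\mu\|W\nabla u\|_2^2\le C_\beta(1+\|\nabla u\|_\infty)E ,
\]
and $E(0)$ does not depend on $n$. We apply the Gronwall lemma, let $n\to\infty$, and interpolate with the $H^2$ bound. Since $\beta$ is arbitrary, the lemma follows.
\end{proof}

The second lemma uses the classical Gevrey series for the heat equation, as in \cite{Jon77}.

\begin{lemma}\label{lem:shear}
For all $V,u_*\in\R^3$ and $T'>0$, a smooth solution of \eqref{eq:main} on $[0,T']\times\R^3$ joins $(\rho_*,V)$ to $(\rho_*,u_*)$.
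\end{lemma}

\begin{proof}
Let $\vartheta$ be of Gevrey class $3/2$, equal to $0$ near $t=0$ and to $1$ near $t=T'$. The series
\[
\Theta(t,z)=\sum_{j\ge0}\vartheta^{(j)}(t)\frac{z^{2j}}{c_S^j\,(2j)!}
\]
converges locally uniformly with all its derivatives, and $\Theta_t=c_S\Theta_{zz}$. Let $\mathbf n$ be a unit vector orthogonal to $u_*-V$, and set
\[
u=V+\Theta\bigl(t,\mathbf n\cdot(x-tV)\bigr)(u_*-V).
\]
Then $\dv u=0$ and $\rho_*\dot u=\mu\Delta u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1 (data and parameters).} The change $(\rho,u)\mapsto(\rho,Ru)(R^2t,Rx)$ only modifies the constant $A$. We may therefore assume that $\Omega\subset B_1$, and it is enough to construct a controlled trajectory in $B_1$. We extend $\log\rho_0$ and $u_0$, and then cut off $\sigma=\rho_0^{1/6}$ and $u_0$, so that Assumption~\ref{ass} and \eqref{eq:data} hold. We take $\zeta=0$ in $B_1$.

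Let $t_0\le T/3$ be so small that Proposition~\ref{prop:runge} and Lemma~\ref{lem:tail} apply. It does not depend on the acceleration. Apply Lemma~\ref{lem:tail} with $\beta=4C_1/t_0$, and choose $M\ge16$ so large that $16/M\le T/3$, $Mt_0\ge66$ and
\begin{equation}\label{eq:close}
\|(\rho^o-\rho_*,u^o)(t_0)\|_{H^s(B_1(x))}\le\tfrac12e^{-C_1M}\qquad\text{for }|x|\ge Mt_0/2 .
\end{equation}
Then choose $\delta<\min\{\delta_0,\,t_0/8,\,1/(2M)\}$. Let $a=a_1\be$, where $0\le a_1\in C_c^\infty((2\delta,3\delta))$ and $\int a_1=M$. Define $\xi$ by $\xi''=a$ and $\xi(0)=\xi'(0)=0$. Then
\[
|\xi(t)|\le1\ \text{ for }t\le4\delta,\qquad |\xi(t_0)|\ge Mt_0/2,\qquad \xi'(t_0)=M\be .
\]
We call $\mathcal W(t)=B_1(-\xi(t))$ the window. Let $(\rho^i,u^i)$ and $F^i$ be given by Proposition~\ref{prop:runge}. In the window, $F^i=0$ and $g=-a$ for all $t\le t_0$.

\emph{Step 2 (gluing in the vacuum).} Let $\chi_2\in C_c^\infty(B_{26})$ equal $1$ on $B_{25}$, and let $\chi_3\in C_c^\infty(B_{13})$ equal $1$ on $B_{12}$. Let $\vartheta(t)$ be smooth, equal to $1$ while $|\xi|\le15$ and to $0$ once $|\xi|\ge20$. We set
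\[
\chi=\vartheta\chi_2+(1-\vartheta)\chi_3,\qquad \rho=\rho^i\mathbf 1_{B_{11}}+\rho^o,\qquad u=\chi u^i+(1-\chi)u^o .
\]
We have $\chi=1$ in $B_{12}$ and $\chi=0$ outside $B_{26}$, and both densities vanish in between. So $(\rho,u)$ is a strong solution with data $(\rho_0,u_0)$, with the same $g$, and with force
\[
F=\chi F^i-[\Lam,\chi](u^i-u^o)\in\cF,\qquad F(0)=0 .
\]
At each time $\chi$ is constant on $\mathcal W(t)$, so $F=0$ there. At time $t_0$ the solution coincides with $(\rho^o,u^o)$ in the window.

\emph{Step 3 (positive density).} We apply Proposition~\ref{prop:wp}(ii) to this solution, keeping $F$ and $g$ and replacing $\sigma$ by $\sigma+\varepsilon\zeta$. For small $\varepsilon>0$ we obtain a solution $(\rho_\varepsilon,u_\varepsilon)$ on $[0,t_0]$ with $\inf\rho_\varepsilon>0$. For $x\in B_1$, set
\[
\tilde\rho(t,x)=\rho_\varepsilon(t,x-\xi(t)),\qquad \tilde u(t,x)=\xi'(t)+u_\varepsilon(t,x-\xi(t)).
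\]
Since $F=0$ and $g=-\xi''$ in the window, $(\tilde\rho,\tilde u)$ solves \eqref{eq:main} in $B_1$. It satisfies \eqref{eq:class} and starts from $(\rho_0,u_0)$. By \eqref{eq:close}, if $\varepsilon$ is small,
\[
\|(\tilde\rho-\rho_*,\,\tilde u-M\be)(t_0)\|_{H^s(B_1)}\le e^{-C_1M}.
\]

\emph{Step 4 (conclusion).} Theorem~\ref{thm:local} leads from this state to $(\rho_*,M\be)$, which is reached at time $t_0+16/M\le2T/3$. On the remaining interval, Lemma~\ref{lem:shear} leads to $(\rho_*,u_*)$.
\end{proof}

\end{document}
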